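# Thue equations of large discriminant have at most $n+2$ solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an irreducible integral binary form of degree $n\ge3$ and sufficiently large absolute discriminant. We prove that $|F(x,y)|=1$ has at most $n+2$ solutions up to sign. If $F$ has $r_1$ real roots and $r_2\ge1$ pairs of non-real roots, we prove the optimal bound $r_1+r_2+1$. In particular, the conjecture of Nagell, Pethő and Lippok on cubic Thue equations holds for all but finitely many classes of forms.

## 1. Introduction

Let $F\in\mathbb Z[x,y]$ be an irreducible form of degree $n\ge 3$, discriminant $D$ and signature $(r_1,r_2)$. Let $N(F)$ be the number of integer solutions of $|F(x,y)|=1$, with $(x,y)$ and $(-x,-y)$ identified.

**Known results.** Bombieri and Schmidt [BS] proved that $N(F)=O(n)$. For $|D|$ large in terms of $n$, the best previous bounds known to us are the following.

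* In general, $N(F)\le 11n-2$, with a refinement in terms of the signature (Akhtari [A2]). For large $n$, $N(F)\le 6n$ (Evertse and Győry [EG]).
* For $n=3$ and $D>0$, $N(F)\le7$ (Okazaki [O]; see also [A1]). Bennett [Be] proved $N(F)\le10$ for every $D$. A conjecture of Nagell, refined by Pethő and Lippok, says that $N(F)\le5$ when $D>361$; see [A1].
* For $n=4$, $N(F)\le26$ (Akhtari [A3]). It is conjectured that $N(F)\le8$ always; see the appendix of [Bh].

Forms of unit rank one were treated classically by Delone and Nagell.

**Theorem 1.** *For every $n\ge3$ there is $D_0(n)$ such that, if $|D|>D_0(n)$, then*
$$N(F)\le r_1+r_2+1\quad\text{if } r_2\ge1,\qquad N(F)\le n+2\quad\text{if }r_2=0 .$$

The hypothesis excludes only finitely many $\mathrm{GL}_2(\mathbb Z)$-classes in each degree [BM]. So both conjectures above hold with at most finitely many exceptions. We do not compute $D_0(n)$, and hence do not obtain the threshold $361$.

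**Sharpness.** The first bound is optimal for every signature. The second is optimal for $n=3,4$, and within one of optimal for all $n$.

To see this, put $P(X)=\prod_{i=1}^{r_1}(X+i)\prod_{j=1}^{r_2}(X-j)^2$. The form
$$y^n+\prod_{i=1}^{r_1}(x+ity)\prod_{j=1}^{r_2}(x-jty)^2$$
has $r_1+r_2+1$ evident solutions, and has signature $(r_1,r_2)$ for large $t$. Its discriminant $\pm n^n\prod_{P'(c)=0}(1+t^nP(c))$ tends to infinity in absolute value. By Capelli's theorem $P(X)+S^n$ is irreducible, so by Hilbert's theorem the form is irreducible for infinitely many positive integers $t$.

The known families $x^3-t^2xy^2+y^3$ and $x^4-t^2x^2y^2+y^4$ both have the solutions $(1,0),(0,1),(\pm t,1)$. The first also has $(1,t^2)$, and the second has $(1,\pm t)$.

**Corollary 2.** *An order of sufficiently large absolute discriminant has at most $5$ monogenizations in degree three, and at most $30$ in degree four.*

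The previous bounds were $7$ and $182$ [Bh]. The corollary follows from Theorem 1 and the reduction in [Bh, §§2.3, 3.3]. That reduction bounds the quartic count by the product of the bounds for cubic and quartic Thue equations of the same discriminant. A reducible cubic form of nonzero discriminant represents $1$ at most four times.

**Method.** One step of our proof resembles the gap principle of Miyazaki and Pink [MP, §6] for $a^x+b^y=c^z$. They expand congruences to first order and use two of them simultaneously. A large modulus must then divide a small expression built from a $2\times2$ determinant of exponents.

Here the modulus is $F$ itself. Too many solutions give two multiplicative relations modulo $F$. Their first-order expansions force $F$ to divide the numerator of a $2\times2$ determinant, and that numerator has too small a degree (§4).

To obtain a first-order expansion we prove a height theorem (§2). It is a variant of the Vojta–Rémond inequality [R] and of Habegger's bounded height theorem [H], and is related to the work of Amoroso, Masser and Zannier [AMZ]. Sections 5 and 6 treat totally real forms.

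## 2. From height relations to derivations

Fix a non-principal ultrafilter on $\mathbb N$. We work with sequences. Statements about them, limits, and the symbols $O,o,\gg,\sim$ are understood along the ultrafilter. Thus bounded sequences converge, and a sequence with finitely many possible values is constant.

Let $\mathbb L$ be the ultrapower of $\mathbb C$. It is an algebraically closed field containing $\mathbb C$ as the constant sequences.

A *scale* is a sequence of positive reals $H\to\infty$. Let $K(H)$, respectively $k(H)$, consist of the sequences of algebraic numbers of bounded degree and logarithmic height $O(H)$, respectively $o(H)$. These are algebraically closed subfields of $\mathbb L$. They are linearly disjoint from $\mathbb C$ over $\overline{\mathbb Q}$, as one checks term by term.

For real exponents, put
$$h\Big(\prod_j x_j^{t_j}\Big)=\frac12\sum_w n_w\Big|\sum_j t_j\log|x_j|_w\Big|,$$
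where $w$ runs over the places of a number field, with the usual weights $n_w$. This extends the Weil height. For a derivation $\partial$ we write $\partial\log x=\partial x/x$.

**Theorem 3.** *Let $H_1,\dots,H_s$ be scales with $H_i=o(H_{i+1})$, and put $k_i=k(H_i)$. Let $x_i=(x_{ij})_j$ be finite tuples in $K(H_i)^*$, with at least one $x_{ij}\notin k_i$. Call a constant real vector $\mu=(\mu_{ij})$ a relation if*
$$h\Big(\prod_{i,j}x_{ij}^{\mu_{ij}/H_i}\Big)=o(1).$$
*Then there are $k_i$-derivations $\partial_i:k_i(x_i)\to\mathbb L$, not all zero, such that $\sum_{i,j}\mu_{ij}\,\partial_i\log x_{ij}=0$ for every relation $\mu$.*

Besides Siegel's lemma over number fields [BG, §2.9], we use two published results.

**(P) The product theorem** of Faltings, in a form that follows from [E]. Fix $\varepsilon>0$ and block sizes $d_1,\dots,d_s$. There is $C$ with the following property. Let $P\ne0$ be a polynomial over a number field, of degree at most $\delta_i$ in the $i$-th block, where $\delta_i/\delta_{i+1}\ge C$ and $\delta_s\ge C$. Suppose that all Taylor coefficients of $P$ at $(y_1,\dots,y_s)$ with $\sum|\alpha_i|/\delta_i<\varepsilon$ vanish. Then some $y_i$ is a zero of a nonzero polynomial of degree at most $C$ and height at most $C(h(P)+\delta_1)/\delta_i$, defined over an extension of degree at most $C$. (For $s=1$, adjoin an unused variable evaluated at a very large integer.)

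**(T) The tropical degree formula** [ST, Theorem 1.1]. Let $Y$ be an irreducible $d$-dimensional subvariety of a torus. If the monomial map with exponent vectors $m^1,\dots,m^d$ is generically finite on $Y$, its degree is at most
$$\sum_\sigma \operatorname{mult}(\sigma)\,\big|\det\big(m^1|_\sigma,\dots,m^d|_\sigma\big)\big| .$$
Here $\sigma$ runs over the maximal cones of the tropical variety of $Y$, and determinants are taken in a lattice basis of the span of $\sigma$.

*Proof of Theorem 3.* Discard the blocks that lie entirely in $k_i$. Let $Y_i$ be the locus of $x_i$ over $k_i$, in a torus with coordinates $X_{ij}$. Put $d_i=\dim Y_i\ge1$ and $d=\sum d_i$.

Choose a transcendence basis $y_i$ among the entries of $x_i$, with corresponding coordinates $U_i$. Choose a basis of $k_i(x_i)$ over $k_i(y_i)$. There is a nonzero $S_i\in k_i[U_i]$ such that multiplication by each $S_iX_{ij}^{\pm1}$ has a matrix over $k_i[U_i]$.

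These data involve finitely many elements of the $k_i$. Term by term they define an irreducible variety $Y=\prod Y_i$ over $\overline{\mathbb Q}$ of bounded degree. The point $x=(x_i)$ is smooth on $Y$, with local coordinates $U-y$.

Suppose the conclusion fails. By linear algebra there are relations $\mu^1,\dots,\mu^d$ such that $(\mu^l\cdot\log(X/x))_l$ is locally biholomorphic on $Y(\mathbb C)$ at $x$.

*Step 1: independent monomials.* Fix a term of the sequence. Take integer vectors $m^l=q\mu^l+O(1)$ with $q\to\infty$. The map $(m^l\cdot\log(X/x))_l$ sends a fixed neighbourhood of $x$ biholomorphically onto a set containing a ball of radius $\gg q$. That ball contains $\gg q^d$ points of $2\pi i\mathbb Z^d$, so the monomial map has degree $\gg q^d$. (This counting idea is from [H].)

By (T), there is a maximal cone $\sigma=\prod\sigma_i$ on whose span the $\mu^l$ are linearly independent. Monomials whose exponents are distinct modulo $\sigma^\perp$ have distinct weights at a general point of $\sigma$. They are therefore linearly independent on $Y$.

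Any $d_i+1$ coordinates on $Y_i$ satisfy an equation of bounded degree, and two of its monomials must have equal weight on $\sigma_i$. Hence the span of $\sigma_i$ is defined by bounded integer equations. So we may take $\sigma^\perp$ to be the same for all terms.

*Step 2: an auxiliary identity.* Choose a scale $T$ so large that $H_s$, and the logarithm of the discriminant of a number field containing all our data, are $o(T)$. Put $N_i=T/H_i$ and $\mathcal N=\prod N_i^{d_i}$. The parallelepiped
$$\Big\{\Big(N_i\sum_l a_l\mu^l_{ij}\Big)_{i,j}:\ |a_l|\le1\Big\}$$
has image of volume $\gg\mathcal N$ modulo $\sigma^\perp=\bigoplus\sigma_i^\perp$. So there is a set $\mathcal M$ of $\gg\mathcal N$ integer points within bounded distance of it, distinct modulo $\sigma^\perp$. Since the $\mu^l$ are relations, the tuple $(x^m)_{m\in\mathcal M}$ has height $o(T)$.

Let $L$ be a large fixed integer and put $Z=U_{11}^{\lfloor N_1/L\rfloor}$. Since $y_{11}\notin k_1$,
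$$h(Z(x))\gg T. \tag{2.1}$$
We seek Laurent polynomials $A_0,\dots,A_L$ supported on $\mathcal M$, not all zero, with
$$A_0+A_1Z+\dots+A_LZ^L=0\quad\text{on }Y. \tag{2.2}$$

Every monomial here has degree $O(N_i)$ in block $i$, uniformly in $L$. Multiply by $S=\prod S_i^{e_i}$, with suitable $e_i=O(N_i)$. All these monomials then act on the function field by matrices of polynomials of degree $O(N_i)$ in $U_i$. Their coefficients have joint height $\sum_iN_i\,o(H_i)=o(T)$.

Thus (2.2) consists of $O(\mathcal N)$ linear equations in $\gg L\mathcal N$ unknowns. For $L$ large enough, Siegel's lemma gives a nonzero solution of height $o(T)$. By Step 1, some $A_l$ is nonzero on $Y$.

*Step 3: non-vanishing.* Give a multi-index $\alpha$ the weight $\sum|\alpha_i|/N_i$. The *index* of a function is the least weight of a nonzero Taylor coefficient at $x$.

Take $A_l$ nonzero on $Y$, and let $P(U)$ be the determinant of multiplication by $SA_l$. This is a nonzero polynomial of degrees $O(N_i)$ and height $o(T)$. By Cayley–Hamilton, $A_l$ divides $P$ in the local ring at $x$.

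If $P$ had index $\gg1$, then (P) would give an algebraic relation for some $y_i$ over $k_i$. This is impossible, so $A_l$ has index $o(1)$.

Choose $\alpha$ of least weight such that the Taylor coefficients $A_{0,\alpha},\dots,A_{L,\alpha}$ are not all zero. Then $|\alpha_i|=o(N_i)$, and (2.2) gives $\sum_lA_{l,\alpha}Z(x)^l=0$. Therefore
$$h(Z(x))\le h(A_{0,\alpha}:\dots:A_{L,\alpha})+\log2. \tag{2.3}$$

*Step 4: heights of Taylor coefficients.* At $x$, each $X_{ij}^{\pm1}$ is a simple root of an equation of bounded degree whose coefficients are polynomials in $U_i-y_i$ of height $O(H_i)$. We apply the usual majorant estimate for implicit functions (Eisenstein's estimate). It gives numbers $R_{i,w}\ge1$ with $\sum_wn_w\log R_{i,w}=O(H_i)$, such that the $\beta$-th Taylor coefficient of $(X_{ij}/x_{ij})^{\pm1}$ has $w$-adic size at most $R_{i,w}^{|\beta|}$.

For $m\in\mathcal M$, the series $X^m/x^m$ is a product of $O(N_i)$ such series from each block. Its $\alpha$-th coefficient is bounded by $\prod_iR_{i,w}^{|\alpha_i|}$, times $2^{O(N_1)}$ at archimedean places. These coefficients therefore have joint height
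$$O\Big(N_1+\sum_i|\alpha_i|H_i\Big)=o(T).$$
Together with Step 2, this shows that the right side of (2.3) is $o(T)$. That contradicts (2.1). ∎

## 3. Relations among solutions

Suppose Theorem 1 is false. Take a sequence of forms of fixed degree and signature with $|D|\to\infty$, each having pairwise non-proportional solutions $P_j=(x_j,y_j)$, $j\in J$. Here
$$\#J=r_1+r_2+2\le n+1\quad\text{if }r_2\ge1,\qquad \#J=n+3\quad\text{if }r_2=0.$$

Factor $F=\prod_aL_a$ into linear forms. Choose the two solutions, say $P_1$ and $P_2$, whose vectors $(\log|L_a(P_j)|)_a$ are closest in the sup norm. Let $H$ be their distance.

After a change of variables, $P_1=(1,0)$ and $F=\pm\prod_a(x-\theta_ay)$. The numbers $u_j=x_j-\theta y_j$ are units of $\mathbb Z[\theta]$. Write $u_{ja}=x_j-\theta_ay_j$ and $\lambda_j=(\log|u_{ja}|)_a$.

If a unit $u\in\mathbb Z[\theta]$ has degree $n$ and logarithmic vector $\lambda(u)$, then its discriminant is a nonzero multiple of $D$. Hence
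$$\log|D|\le n(n-1)\big(\|\lambda(u)\|+\log2\big). \tag{3.1}$$
Taking $u=u_2$ shows that $H$ is a scale. Put $K=K(H)$, $k=k(H)$ and $\mathbb F=K\mathbb C\subset\mathbb L$.

By Liouville's inequality, $\operatorname{val}(x)=-\lim H^{-1}\log|x|$ is a real-valued non-archimedean valuation on $K$, trivial on $k$. Extend it to $\mathbb F$, trivially on $\mathbb C$, by a Gauss extension followed by an algebraic extension.

Write $P_j=\alpha_jP_1+\beta_jP_2$. Choose a bounded integer $c$ with all $\alpha_j+c\beta_j\neq0$, and put
$$\xi_a=\frac1{u_{2a}-c}\in K,\qquad p_j=\frac{-\beta_j}{\alpha_j+c\beta_j}.$$
These are the roots and the solutions in a new coordinate on $\mathbb P^1$. They are all distinct, and
$$u_{ja}=(\alpha_j+c\beta_j)\,\frac{\xi_a-p_j}{\xi_a}. \tag{3.2}$$

We attach to each index a vector $\mathbf v_j\in\mathbb R^n/\mathbb R(1,\dots,1)$. Let $\mathbf 1_a$ denote the standard basis vectors.

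* Call $j$ **low** if $\|\lambda_j\|=O(H)$. Then $p_j\in K$. Put $H_j=H$ and $\mathbf v_j=\lim\lambda_j/H$.
* Otherwise call $j$ **high**. Let $\xi_{a(j)}$ be the root nearest to $p_j$, and put $H_j=-\log|p_j-\xi_{a(j)}|$. Since $\log|\xi_a-\xi_b|=O(H)$ for $a\ne b$, (3.2) gives $H=o(H_j)$ and $\mathbf v_j:=\lim\lambda_j/H_j=-\mathbf 1_{a(j)}$. Also $p_j\in K(H_j)\setminus k(H_j)$.

Each $\lambda_j$ has coordinate sum zero. So the choice of $H$ gives:
$$\text{the vectors }\mathbf v_j\text{ of the low indices are pairwise distinct.}\tag{3.3}$$

We shall use the following specialization rule.

**(S)** *A polynomial over $\mathbb F$ that vanishes at $(p_j)_{j\ \mathrm{high}}$ also vanishes at $(\xi_{a(j)})_{j\ \mathrm{high}}$.*

By linear disjointness it suffices to check this over $K$. The second value is then an element of $K$ of size at most $\exp(O(H)-\min_{j\ \mathrm{high}} H_j)$, so it is zero. In particular, each high $p_j$ is transcendental over $\mathbb F$.

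Define
$$W=\Big\{\mu\in\mathbb R^J:\ \sum_j\mu_j\mathbf v_j=0,\ \ \sum_{j\text{ low}}\mu_j=0\Big\}.$$
The $\lambda_j$ lie in a fixed space of dimension $r_1+r_2-1$. Hence
$$\dim W\ge\#J-r_1-r_2. \tag{3.4}$$

Let $V\subset W$ be a subspace. Its *support* $\operatorname{supp}V$ is the set of coordinates not identically zero on $V$. Let $M(V)$ be the set of integer vectors in the smallest rational subspace containing the low parts of all $\mu\in V$. For $m\in M(V)$ put $f_m(z)=\prod_{j\text{ low}}(z-p_j)^{m_j}$. Let $\mathcal X(V)$ be the set of all quotients $f_m(\xi_a)/f_m(\xi_b)$.

A **deformation** of $V$ consists of a derivation $\partial$ of $\mathbb L$, zero on $k$ and on $\mathbb C$, together with elements $\dot p_j\in\mathbb L$ for the high indices. We require that, for every $\mu\in V$,
$$c_\mu=\sum_{j\text{ low}}\mu_j\,\partial\log(\xi_a-p_j)-\sum_{j\text{ high}}\frac{\mu_j\dot p_j}{\xi_a-p_j}\quad\text{is independent of }a. \tag{3.5}$$
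For low $j$ we put $\dot p_j=\partial p_j$. A deformation may be multiplied by any element of $\mathbb L$.

Let $E$ be the field generated over $k$ by the $\xi_a$ and the low $p_j$.

**Lemma 4.** *Every subspace $V\subset W$ has a deformation with one of the following properties.*

*(A) Either $\partial x\ne0$ for some $x\in\mathcal X(V)$, or $\dot p_j\neq0$ for some high $j\in\operatorname{supp}V$.*

*(B) All indices in $\operatorname{supp}V$ are low, and the constants of $\partial$ in $E$ are exactly $k$.*

*Moreover, if $j,l\in\operatorname{supp}V$ are high, $H_j\sim H_l$, and $p_l=R(p_j)$ with $R\in K(z)$, then $\dot p_l=R'(p_j)\dot p_j$.*

*Proof.* Suppose first that the support is low and $\mathcal X(V)\subset k$. Then every derivation vanishing on $k$ satisfies (3.5). On a transcendence basis $(t_i)$ of $E/k$, put $\partial t_i=\gamma_it_i$, with $\gamma_i\in\overline{\mathbb Q}$ linearly independent over $\mathbb Q$. This gives (B).

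Otherwise apply Theorem 3. At scale $H$, use the numbers $f_m(\xi_a)/f_m(\xi_1)$ with $m$ in a basis of $M(V)$. Group the high indices of the support into classes of comparable $H_j$. For a class with representative scale $H'$, use the numbers $u_{ja}/u_{j1}$. These generate the same field over $k(H')$ as the corresponding $p_j$.

For $\mu\in V$, the monomial $\prod_j(u_{ja}/u_{j1})^{\mu_j/H_j}$ has height $o(1)$. Indeed, its factors are units, and its archimedean logarithms tend to zero by the definition of $W$.

Let $\partial$ and $\partial_{H'}$ be the derivations obtained at the scales $H$ and $H'$. Put $\dot p_j=\lim(H'/H_j)\cdot\partial_{H'}p_j$. By (3.2) we get (3.5), property (A), and the last assertion.

In both cases $\partial$ extends to $\mathbb L$, vanishing on $\mathbb C$, by linear disjointness. ∎

For a deformation of $V$ and $\mu\in V$, put
$$G_\mu(z)=\sum_{j\text{ low}}\frac{\mu_j}{z-p_j},\qquad B_\mu(z)=c_\mu+\sum_{j\in J}\frac{\mu_j\dot p_j}{z-p_j}.$$
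Then $G_\mu$ vanishes to order at least two at infinity, and (3.5) says
$$B_\mu(\xi_a)=G_\mu(\xi_a)\,\partial\xi_a\qquad(1\le a\le n). \tag{3.6}$$

**Lemma 5.** *The map $j\mapsto a(j)$ is injective on high indices. Consequently, a nonzero $\mu\in W$ with zero low part exists only if there are $n$ high indices, and it is then constant on them.*

*Proof.* If $a(j)=a(l)$, then $W$ contains the vector $\mu=(1,-1)$ supported on $j,l$. Apply Lemma 4 to its span. Here $G_\mu=0$, so $B_\mu$ has $n\ge3$ zeros and at most two poles. Thus $B_\mu=0$, contradicting (A). The last assertion follows because the only relation among the $\mathbf 1_a$ is $\sum_a\mathbf 1_a=0$. ∎

## 4. Using two relations simultaneously

For $\mu,\nu\in V$, consider
$$\Delta_{\mu\nu}=G_\mu B_\nu-G_\nu B_\mu .$$
By (3.6) this vanishes at every $\xi_a$. Its double poles cancel, and it vanishes to order at least two at infinity. Therefore
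$$\Delta_{\mu\nu}(z)=\frac{\prod_a(z-\xi_a)}{\prod_{j\in\operatorname{supp}V}(z-p_j)}\;\ell_{\mu\nu}(z),\qquad \deg\ell_{\mu\nu}\le\#\operatorname{supp}V-n-2, \tag{4.1}$$
with $\ell_{\mu\nu}$ a polynomial. This is our analogue of the divisibility in [MP]. We now show that the determinants cannot all vanish.

**Proposition 6.** *Let $V\subset W$ have dimension $e\ge2$, with $\#\operatorname{supp}V<n(e-1)+2$. Suppose that every nonzero vector of $V$ has nonzero low part. Then, for the deformation of Lemma 4, some $\Delta_{\mu\nu}$ is nonzero.*

*Proof.* Suppose that they all vanish.

*Step 1: the high points do not move.* Let $j\in\operatorname{supp}V$ be high. Choose $\mu$ with $\mu_j\neq0$, and $\nu\neq0$ with $\nu_j=0$. The residue of $\Delta_{\mu\nu}$ at $p_j$ is $-\mu_j\dot p_jG_\nu(p_j)$. As $p_j$ is transcendental over $\mathbb F$, we have $G_\nu(p_j)\ne0$. So $\dot p_j=0$.

*Step 2: the relations come from one rational function.* The function $\rho=B_\mu/G_\mu$ is independent of $\mu\neq0$. Extend $\partial$ to $\mathbb L(z)$ by $\partial z=\rho$. Then
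$$\sum_{j\text{ low}}\mu_j\,\partial\log(z-p_j)=c_\mu. \tag{4.2}$$
Writing a prime for $d/dz$, we have $(\partial f)'=\partial(f')+\rho'f'$. Differentiating (4.2) thus gives $\partial G_\mu=-\rho'G_\mu$.

Let $C\subset\mathbb L$ and $C_1\subset\mathbb L(z)$ be the fields of constants of $\partial$. The field $C$ is algebraically closed, and $C_1$ is linearly disjoint from $\mathbb L$ over $C$. For independent $\mu,\nu$, the field $C_1$ contains $G_\mu/G_\nu\notin\mathbb L$. So $C_1$ is a function field in one variable over $C$. By Lüroth's theorem it has genus zero, say $C_1=C(g)$.

Since also $\partial(g')=-\rho'g'$, we have $G_\mu/g'\in C(g)$. Hence $G_\mu\,dz$ is the pullback under $g$ of a differential over $C$. That differential has only simple poles, because $G_\mu\,dz$ does.

Let $\mathcal B$ be the set of all these poles, as $\mu$ varies. After a Möbius transformation over $C$, we may assume that $\infty$ is neither in $\mathcal B$ nor among the $g(\xi_a)$. Comparing residues gives
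$$\sum_{j\text{ low}}\mu_j[p_j]=\sum_{b\in\mathcal B}\tilde\mu_b\,g^*[b],\qquad\sum_b\tilde\mu_b=0, \tag{4.3}$$
with $\tilde\mu_b\in C$. Thus $\#\mathcal B\ge e+1$, and $g^{-1}(\mathcal B)$ consists of low points of the support.

By (4.3) and linearity, the expression
$$\sum_{j\text{ low}}\mu_j\,\partial\log(t-p_j)-\sum_b\tilde\mu_b\,\partial\log(g(t)-b)$$
has the same value for $t=z$ and for $t=\xi_a$. Comparing (3.5) and (4.2), we find
$$\partial\big(g(\xi_a)\big)\sum_b\frac{\tilde\mu_b}{g(\xi_a)-b}=0 .$$
Take $\mu\ne0$. Whichever factor vanishes, $g(\xi_a)\in C$, since $C$ is algebraically closed.

The vectors of the form (4.3) make up a subspace defined over $\mathbb Q$, which therefore contains $M(V)$. So every element of $\mathcal X(V)$ has a power in $C$, and $\partial$ kills $\mathcal X(V)$. Together with Step 1, this excludes (A). Hence (B) holds.

*Step 3: two low vectors coincide.* Renormalize $g$ over $C$ so that $0,1,\infty\in\mathcal B$. These three fibres determine $g$, so $g\in E(z)$. By (B), the set $\mathcal B$ and the values $g(\xi_a)$ lie in $\mathbb P^1(k)$.

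The Riemann–Hurwitz formula gives $\#\operatorname{supp}V\ge(e-1)\deg g+2$. Thus $\deg g<n$, and the $g(\xi_a)$ are not all equal.

We work on the Berkovich projective line over the completion of $(K,\operatorname{val})$, which is a tree. Let $\zeta$ be the Gauss point. Distinct points of $\mathbb P^1(k)$ lie in distinct components of the complement of $\zeta$. We use two standard facts [BR, Ch. 9]:

* The map $g$ is continuous and $g^{-1}(\zeta)$ is finite.
* For each $\eta\in g^{-1}(\zeta)$, each component of the complement of $\zeta$ is the image of a component of the complement of $g^{-1}(\zeta)$ adjacent to $\eta$.

Let $\mathcal T$ be the subtree spanned by the $\xi_a$. The finite set $\Sigma=\mathcal T\cap g^{-1}(\zeta)$ is nonempty, as the $g(\xi_a)$ are not all equal. Choose $\eta\in\Sigma$ such that the rest of $\Sigma$ lies in at most one direction from $\eta$.

Since $\#\mathcal B\ge3$, there are two components $U,U'$ adjacent to $\eta$, in directions containing no point of $\Sigma$, whose images contain distinct points of $\mathcal B$. They contain low points $p_j$ and $p_l$ respectively.

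Neither direction contains a root. Indeed, $g(\xi_a)\in\mathbb P^1(k)\setminus\mathcal B$, so $\xi_a\notin U\cup U'$. A path from $\eta$ to $\xi_a$ in one of these directions would therefore meet $\Sigma$ again.

So the path from $p_j$ to $p_l$ meets $\mathcal T$ only at $\eta$. This means that $\operatorname{val}\frac{\xi_a-p_j}{\xi_a-p_l}$ is independent of $a$. Hence $\mathbf v_j=\mathbf v_l$, contradicting (3.3). ∎

**Corollary 7.** *Every two-dimensional subspace $V\subset W$ has $\#\operatorname{supp}V\ge n+2$.*

*Proof.* Suppose $V$ contains a nonzero vector with zero low part. By Lemma 5 the support contains $n$ high indices, and a second vector of $V$ contributes at least two low ones. Otherwise apply Proposition 6 and (4.1). ∎

If $r_2\ge1$, then $\#J\le n+1$ and $\dim W\ge2$ by (3.4). This contradicts Corollary 7, and **proves Theorem 1 when $r_2\ge1$.**

## 5. Totally real forms: reduction to three configurations

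Now $r_2=0$, $\#J=n+3$ and $\dim W\ge3$. Let $e_j\in W^*$ be the coordinate functionals. By Corollary 7, the common kernel of any two has dimension at most one. Therefore
$$\dim W=3,\quad\text{and the }e_j\text{ are pairwise linearly independent.}$$
We regard the $e_j$ as distinct real points of the plane $\mathbb P(W^*)$.

### 5.1. Frames

A *frame* is a lattice in $\mathbb F^2$ over the valuation ring $\mathcal O$ of $\mathbb F$. It divides $\mathbb P^1(\mathbb F)$ into residue *classes*. Assign a low index $j$ to the class of $p_j$, and a high index $j$ to the class of $\xi_{a(j)}$. A class has *type* $(m,r)$ if it contains $m$ indices and $r$ roots. Thus
$$\sum_{\text{classes}}(m-r)=3. \tag{5.1}$$

For low $j$, let $\tau_{ja}$ be the valuation of the determinant of primitive vectors representing $p_j$ and $\xi_a$. It is positive if they lie in the same class, and zero otherwise. For high $j$, put $\tau_{ja}=1$ if $a=a(j)$, and $\tau_{ja}=0$ otherwise.

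By invariance of cross-ratios, $\mathbf v_j+(\tau_{ja})_a$ is the same for all low $j$. Put $\Phi_a(\mu)=\sum_j\tau_{ja}\mu_j$. Then $W$ is defined by
$$\sum_{j\text{ low}}\mu_j=0,\qquad\Phi_1=\dots=\Phi_n. \tag{5.2}$$
Since $W$ has codimension $n$, the $\Phi_a$ are affinely independent. Let $\phi\in W^*$ be their common restriction.

**Lemma 8.** *In every frame the following hold.*

*(a) At most one index lies in a class without roots.*

*(b) If $m\ge2$ then $r\le m-1$. If $m\le1$ then $r\le1$.*

*(c) At most one class has type $(1,1)$ or $(0,1)$.*

*(d) At most four classes contain indices.*

*Proof.* Part (a) follows from (3.3).

A class with $r\ge1$ roots gives $r-1$ independent relations among its $m$ functionals $e_j$. These functionals have rank at least $\min(m,2)$. This proves (b).

A class of type $(1,1)$ makes $\phi$ a nonzero multiple of its $e_j$. A class of type $(0,1)$ has $\Phi_a=0$, and so makes $\phi=0$. The $e_j$ are pairwise independent and the $\Phi_a$ are distinct, so (c) follows.

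Part (d) follows from (b), (c) and (5.1). ∎

By (d), applied in a frame where three chosen points are $0,1,\infty$,
$$\text{no five low points have all their cross-ratios in }\mathbb C. \tag{5.3}$$

### 5.2. There are no high indices

**Lemma 9.** *Suppose that there are at least three low indices, and that every sum-zero vector on them is the low part of an element of $W$. Then no deformation of $W$ has the following property. For each high $j$, the quotient $\dot p_j/(p_j-\xi_{a(j)})$ is given by a rational function over $K$ of the high points that is regular and equal to $1$ at the specialization in (S).*

*Proof.* Suppose such a deformation exists. Let $x=f_m(\xi_a)/f_m(\xi_b)$, and extend $m$ to $\mu\in W$. Let $\mu_{(a)}$ be the coefficient of the high index attached to $a$, or zero if there is none.

By (3.5), $\partial\log x$ is a rational function of the high points that specializes to $\mu_{(b)}-\mu_{(a)}$. This equals $\operatorname{val}(x)$, because $\mu\in W$. The same holds for products of such numbers $x$.

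Take any three low points and any three roots, and label each triple $1,2,3$. As in [EGST], we use a vanishing $3\times3$ determinant. The matrix $(\xi_a-p_j)$ has rank two, so
$$\sum_{\pi\in S_3}T_\pi=0,\qquad T_\pi=\operatorname{sgn}(\pi)\prod_{j=1}^3\frac{\xi_{\pi(j)}-p_j}{\xi_j-p_j}.$$
Applying $\partial$ and then (S) repeatedly gives $\sum_\pi\operatorname{val}(T_\pi)^iT_\pi=0$ for all $i\ge0$. Hence the terms of any given valuation sum to zero.

No term vanishes. No two terms of opposite parity cancel, since the $2\times2$ minors are nonzero. So the terms fall into groups of sizes $6$, or $3+3$, or $2+4$ with the pair of equal parity.

The valuations of the even terms have the same sum as those of the odd terms. In the last two cases this forces the two groups to have the same valuation, which is absurd. So all $\operatorname{val}(T_\pi)$ equal $\operatorname{val}(T_{\rm id})=0$. As the roots were arbitrary, the three low vectors coincide, contradicting (3.3). ∎

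By Lemma 5 there are at least three low indices. Take the deformation of $W$ given by Lemma 4.

*Exactly three low indices.* There are then $n$ high indices, and their vectors span $\mathbb R^n/\mathbb R(1,\dots,1)$. So every sum-zero low vector extends to an element of $W$. By (A) and (3.5), some high $\dot p_j$ is nonzero.

Let $\mu$ be $1$ on the high indices and $0$ on the low ones. Then $B_\mu\ne0$, and $B_\mu$ vanishes at all the roots. After scaling the deformation,
$$B_\mu=\prod_{j\text{ high}}\frac{z-\xi_{a(j)}}{z-p_j},\qquad\text{so}\qquad\frac{\dot p_j}{p_j-\xi_{a(j)}}=\prod_{\substack{l\text{ high}\\ l\neq j}}\frac{p_j-\xi_{a(l)}}{p_j-p_l}.$$
This contradicts Lemma 9.

*At least four low indices.* Now Proposition 6 applies to $V=W$. Regard $G$ and $B$ as $W^*$-valued functions of $z$. By (4.1), their cross product is
$$G\times B=\frac{\prod_a(z-\xi_a)}{\prod_j(z-p_j)}\,\ell^*(z),$$
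where $\ell^*$ is a nonzero polynomial of degree at most one, with coefficients in $W\otimes\mathbb L$. We have $\langle G,\ell^*\rangle=\langle B,\ell^*\rangle=0$.

Let $\mathcal S$ be the space of all $\ell=\ell_0+z\ell_1$ with $\langle G,\ell\rangle=0$. Equivalently, $e_j(\ell(p_j))=0$ for every low $j$. This space is nonzero and is defined over $\mathbb F$.

The three components of $G$ are linearly independent. So for $0\neq\ell\in\mathcal S$ the vectors $\ell_0,\ell_1$ are independent. Their common annihilator is a point $\omega\in\mathbb P(W^*\otimes\mathbb L)$, which we call the *centre* of $\ell$. The map sending $e$ to the zero of $e(\ell(z))$ is projection from $\omega$. It sends each low $e_j\ne\omega$ to $p_j$. We note two consequences.

1. If some centre equals $e_i$, then the low points other than $p_i$ have all their cross-ratios in $\mathbb C$.
2. If $\dim\mathcal S\ge2$, then every low $e_i$ is a centre. This is because $e_i(\ell(z))$ is a multiple of $z-p_i$ for all $\ell\in\mathcal S$.

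Suppose that $j$ is high. Since $\ell^*(p_j)\ne0$, the product $G\times B$ has a pole at $p_j$, so $\dot p_j\ne0$. The residue of $\langle B,\ell^*\rangle$ then gives
$$e_j(\ell^*(p_j))=0. \tag{5.4}$$
If $\dim\mathcal S=1$, the transcendence of $p_j$ forces $e_j$ to be the centre. So, whatever the dimension of $\mathcal S$, consequences 1 and 2 show that five low indices would contradict (5.3).

There are therefore exactly four low indices. Then $W$ maps isomorphically onto the sum-zero low vectors, and $\dim\mathcal S=2$. Take a basis $\ell^1,\ell^2$ of $\mathcal S$ over $\mathbb F$. For high $j\ne l$, (5.4) shows that $(p_j,p_l)$ is a zero of
$$e_j(\ell^1(X))\,e_l(\ell^2(Y))-e_j(\ell^2(X))\,e_l(\ell^1(Y)).$$

This polynomial is nonzero. Otherwise one of $e_j,e_l$ would annihilate all of $\mathcal S$, or both would annihilate the same nonzero element. In view of consequence 2, some nonzero element would then have two distinct centres.

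By linear disjointness and transcendence, $p_l=R(p_j)$ for some $R\in\mathrm{PGL}_2(K)$. By (S), $R(\xi_{a(j)})=\xi_{a(l)}$. Hence $H_l=H_j+O(H)$, and Lemma 4 gives $\dot p_l=R'(p_j)\dot p_j$.

Fix $j$, and scale the deformation so that $\dot p_j=p_j-\xi_{a(j)}$. Then
$$\frac{\dot p_l}{p_l-\xi_{a(l)}}=\frac{R'(p_j)\,(p_j-\xi_{a(j)})}{R(p_j)-R(\xi_{a(j)})}$$
specializes to $1$. This contradicts Lemma 9.

**So all indices are low, and $\mathcal S\neq0$.**

### 5.3. The possible configurations

Choose $0\ne\ell\in\mathcal S$ over $\mathbb F$, with centre $\omega$. By (5.3) and consequence 1, $\omega$ is none of the $e_j$. So every $p_j$ is the projection of $e_j$ from $\omega$.

Represent $\omega$ by a primitive vector of $W^*\otimes\mathcal O$, with reduction $\bar\omega$. Use the frame $(W^*\otimes\mathcal O)/\mathcal O\omega$. Its classes correspond to the lines through $\bar\omega$, and each $e_j$ lies on the line of its class. At most one index has $e_j=\bar\omega$; if there is one, call it $j_0$.

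**Claim.** *A class contains at most two indices other than $j_0$. If it contains two, say $j$ and $j'$, then $\mathbf v_j-\mathbf v_{j'}$ is a nonzero multiple of $\mathbf 1_a$ for some root $\xi_a$ in that class.*

To prove this, let $j,j'\neq j_0$ lie in one class. Let $\Pi\subset W^*$ be the real span of $e_j,e_{j'}$, and take a real vector $e\notin\Pi$. Write $\omega=\omega_0+\epsilon e$ with $\omega_0\in\Pi\otimes\mathcal O$. Then $\operatorname{val}\epsilon>0$, and $\epsilon\ne0$ because $p_j\ne p_{j'}$.

Take the image of $\Pi\otimes\mathcal O$ as a second frame. In it, each $e_l\in\Pi$ reduces to itself. Each $e_l\notin\Pi$ reduces to $\bar\omega$, since $e\equiv-\omega_0/\epsilon$ modulo $\omega$.

Thus each index other than $j_0$ in the original class is the only index in its new class. By Lemma 8 there are just two of them, and their new classes have types $(1,0)$ and $(1,1)$. Every new class except that of $\bar\omega$ lies in the original class. This proves the claim.

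Return to the first frame. There are at least six indices, and at most one lies in a class without roots. By the claim, the roots occupy at least two classes. Also, some class containing a root has just one or two indices, so $\phi\ne0$. Since $\phi$ lies on the line of every class containing a root, $\phi=\bar\omega$ projectively.

It follows that there is no class of type $(0,1)$, and that a class of type $(1,1)$ must contain $j_0$. So the occupied classes without $j_0$ have type $(2,1)$, except for at most one of type $(1,0)$. Each contributes $1$ to (5.1).

If $j_0$ exists, its class must have type $(1,1)$. The other types are excluded as follows.

* Type $(1,0)$ or $(3,1)$ would give $n\le2$, by (5.1).
* Type $(2,1)$ would make $\phi$ a positive combination of $e_{j_0}$ and another $e_j$. But $\phi$ is proportional to $e_{j_0}$.
* In type $(3,2)$, let $j,j',a$ be as in the claim, and let $b$ be the other root. Reducing $\Phi_a$ and $\Phi_b$ modulo $e_{j_0}$ shows that $(\tau_{ja},\tau_{j'a})$ and $(\tau_{jb},\tau_{j'b})$ are proportional. But the claim, together with a root outside the class, gives $\tau_{jb}=\tau_{j'b}$ and $\tau_{ja}\neq\tau_{j'a}$.

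So the roots lie in distinct classes. Relabel the indices in the class of $\xi_a$ as $a$, or as $a,a'$. For such an index $j$ write $\tau_j=\tau_{ja}$. By (3.3) we may arrange that $0<\tau_a<\tau_{a'}$. By (5.1), only three configurations remain:

* **(I)** $n=3$, with indices $1,1',2,2',3,3'$.
* **(II)** $n=3$, with indices $1,1',2,2',3$ and an index $0$ in a class without roots.
* **(III)** $n=4$, with indices $1,1',2,2',3,3',4$.

## 6. Excluding the three configurations

For each pair $a,a'$ put $c_a=\tau_{a'}/(\tau_{a'}-\tau_a)>1$, so that $c_a\tau_a+(1-c_a)\tau_{a'}=0$. With $a\in\{1,2,3\}$ read cyclically, put
$$w_{ja}=(\theta_{a+1}-\theta_{a+2})\,u_{ja}.$$
These numbers are real, and $w_{j1}+w_{j2}+w_{j3}=0$.

### 6.1. Short units lie in proper subfields

We first show that $\log D\gg H$. Suppose that $\log D=o(H)$. Put
$$z=-w_{11}/w_{13},\qquad z'=-w_{1'1}/w_{1'3},\qquad t=\tau_{1'}/\tau_1.$$

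Each conjugate of $z$ or of $1-z$ is a cross-ratio of $p_1$ and three roots. Since the roots lie in distinct classes, replacing $p_1$ by $p_{1'}$ multiplies its valuation by $t$. The finite places contribute only $O(\log D)$ to the heights, because the $u_j$ are units. Hence $z'z^{-t}$ and $(1-z')(1-z)^{-t}$ have height $o(H)$.

Since $\operatorname{val}z\neq0$, we have $z\notin k$. Theorem 3 gives a nonzero derivation of $k(z,z')$ with
$$\frac{\partial z'}{z'}=t\,\frac{\partial z}{z},\qquad\frac{\partial z'}{1-z'}=t\,\frac{\partial z}{1-z}.$$
These equations force $z=z'$, which is false.

By (3.1), there is therefore a constant $\kappa>0$ such that
$$\text{every unit }u\in\mathbb Z[\theta]\text{ with }\|\lambda(u)\|\le\kappa H\text{ lies in a proper subfield of }\mathbb Q(\theta). \tag{6.1}$$

### 6.2. Configuration (III)

By Dirichlet's theorem, choose fixed integers $q\ge1$ and $m_a$ with all $|m_a-qc_a|$ very small. Put
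$$\gamma_a=u_a^{m_a}u_{a'}^{\,q-m_a},\qquad\gamma_{ab}=\gamma_a/\gamma_b .$$
By (6.1), the units $\gamma_{12}$, $\gamma_{13}$ and their product lie in proper subfields.

Non-torsion units from different quadratic subfields have logarithmic vectors $(x,x,-x,-x)$ and $(y,-y,y,-y)$, up to ordering, with $xy\ne0$. Their product lies in no proper subfield. So all the $\gamma_{ab}$ lie in a single proper subfield. After permuting $1,2,3$, their conjugates satisfy $\gamma^{(1)}=\gamma^{(2)}$ and $\gamma^{(3)}=\gamma^{(4)}$.

For $\{a,b,c\}=\{1,2,3\}$ put $Z_a=|(\xi_4-\xi_a)(\xi_b-\xi_c)|$. The points $p_a,p_{a'}$ lie in the class of $\xi_a$. So (3.2) gives, for some constant $\kappa'>0$,
$$\big|\gamma_{ab}^{(c)}/\gamma_{ab}^{(4)}\big|=(Z_b/Z_a)^q\,\big(1+O(e^{-\kappa'H})\big).$$
Taking $c=3$ gives $Z_2/Z_1=1+O(e^{-\kappa'H})$.

The roots are real, so $Z_3$ equals $Z_1+Z_2$ or $|Z_1-Z_2|$. The second alternative is impossible, because $\operatorname{val}(Z_3/Z_1)=0$. Hence $Z_3/Z_1\to2$. Taking $c=2$ now gives $(\gamma_{13}^{(2)})^2\to2^q$.

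There are only finitely many units of degree at most two with bounded conjugates. So $2^q$ is a unit, a contradiction.

### 6.3. The cubic configurations

Let $n=3$. We first show that every $\mu\in W$ is an exact relation:
$$\sum_j\mu_j\lambda_j=0. \tag{6.2}$$
By Dirichlet's theorem there are integer vectors $m$ arbitrarily close to positive integer multiples $q\mu$. By (6.1), the unit $\prod u_j^{m_j}$ is then $\pm1$. So $m/q$ is an exact relation. The constant exact relations form a subspace of $\mathbb R^J$, which is closed, and (6.2) follows.

As in Okazaki's work [O], we use the vectors $Q_j=(\log|w_{ja}|)_a$. They differ from the $\lambda_j$ by a common translation. Let $\delta_a(Q)=Q^{(a+1)}-Q^{(a+2)}$, so that $\delta_1+\delta_2+\delta_3=0$. For $j$ in the class of $\xi_a$, put $\varepsilon_j=w_{ja}/w_{j,a+2}$. Then
$$\operatorname{val}\varepsilon_j=\tau_j>0,\qquad\delta_a(Q_j)=\log(1+\varepsilon_j).$$

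**Configuration (II).** By (5.2) and (6.2), $Q_0=c_aQ_a+(1-c_a)Q_{a'}$ for $a=1,2$. Hence $\delta_1(Q_0)$ and $\delta_2(Q_0)$ tend to zero. The three nonzero real numbers $w_{0a}$ then have asymptotically equal absolute values and sum zero. This is impossible.

**Configuration (I).** By (5.2) and (6.2), the vector $Q_*=c_aQ_a+(1-c_a)Q_{a'}$ is independent of $a$, and
$$\sum_{a=1}^3\frac{Q_a-Q_*}{\tau_a}=0. \tag{6.3}$$
We have $\delta_a(Q_*)\sim c_a\varepsilon_a$. Therefore
$$\sum_{a=1}^3c_a\varepsilon_a\,(1+o(1))=0. \tag{6.4}$$

Modulo constant vectors, $Q_*=o(1)$ and $Q_a=\log|\varepsilon_a|\,\mathbf 1_a+o(1)$. So by (6.3) the three numbers $\tau_a^{-1}\log|\varepsilon_a|$ agree up to $o(1)$.

Let $d_{jl}=|\det(P_j,P_l)|$, a positive integer. We have the identities
$$|w_{j1}w_{j2}w_{j3}|=\sqrt D,\qquad|w_{ja}w_{lb}-w_{jb}w_{la}|=\sqrt D\,d_{jl}\quad(a\neq b).$$
They give
$$d_{aa'}\sim D^{-1/6}\,|\varepsilon_a^2/\varepsilon_{a'}|^{1/3},\qquad d_{ab}\sim D^{-1/6}\,|\varepsilon_a\varepsilon_b|^{-1/3}. \tag{6.5}$$
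Since $d_{aa'}\ge1$, we get the classical gap principle $\tau_{a'}\ge2\tau_a$. Equivalently, $1<c_a\le2$.

If $\tau_1=\tau_2=\tau_3$, then $|\varepsilon_1|\sim|\varepsilon_2|\sim|\varepsilon_3|$. Now (6.4) gives $\pm c_1\pm c_2\pm c_3=0$, which is impossible for numbers in $(1,2]$.

By (6.4) the least $\tau_a$ occurs at least twice. So we may assume $\tau_1=\tau_2<\tau_3$, and then $\varepsilon_1\varepsilon_2<0$. Put $z_j=w_{j1}/w_{j2}$. We have $z_1\sim-\varepsilon_1$ and $z_2=1/\varepsilon_2$, so $z_1z_2>0$. Applying $\delta_3$ to (6.3) gives
$$z_1z_2=1+O(\varepsilon_3).$$

Now $|w_{j3}|^3=\sqrt D\,|z_j+2+z_j^{-1}|$, so $|w_{13}/w_{23}|=1+O(\varepsilon_3)$. For $j=1,2$ we also have
$$\sqrt D\,d_{j3}=|w_{32}|\,|w_{j3}-\varepsilon_3w_{j2}|=|w_{32}w_{j3}|\,(1+O(\varepsilon_3)).$$
Hence $d_{13}/d_{23}=1+O(\varepsilon_3)$. By (6.5), $d_{13}\varepsilon_3\to0$. So the integers $d_{13}$ and $d_{23}$ are equal.

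It follows that $P_1+P_2$ or $P_1-P_2$ is a nonzero integer multiple of the primitive vector $P_3$. Thus $d_{12}\ge d_{13}$. But (6.5) gives $d_{12}/d_{13}\sim|\varepsilon_3/\varepsilon_2|^{1/3}\to0$.

This contradiction excludes the last configuration and completes the proof of Theorem 1. ∎
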